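\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\title[Half-line localization]{Anderson localization for the half-line almost Mathieu operator below the arithmetic transition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $1<\lambda<e^{\beta(\alpha)}$ the almost Mathieu operator on the line has purely singular continuous spectrum at every phase. We prove that throughout this regime its restriction to a half-line has Anderson localization for almost every phase, for the Dirichlet and for every other fixed boundary condition. Spectral averaging gives this only for an unspecified full measure set of boundary conditions. The proof shows that, as the phase varies, the energies of edge states cross those of bulk states transversally. It rests on a formula for the velocity of bulk states through the Borel transform of the density of states, which turns transversality into a boundary uniqueness problem.
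\end{abstract}
\maketitle

\section{Introduction}

Aubry and Andr\'e \cite{AA} predicted that an incommensurate cosine potential localizes all states once it is strong enough to make the Lyapunov exponent positive. Their model is the almost Mathieu operator on $\ell^2(\Z)$,
\begin{equation}\label{amo}
(H_{\alpha,\theta}u)(n)=u(n+1)+u(n-1)+2\lambda\cos2\pi(\theta+n\alpha)\,u(n),
\end{equation}
with irrational frequency $\alpha$, phase $\theta\in\T=\R/\Z$ and coupling $\lambda>1$. The prediction holds for Diophantine $\alpha$ and a.e.\ $\theta$ \cite{J}, and fails for sufficiently Liouville $\alpha$ \cite{G76,AS}. The deciding quantity is
\[
\beta(\alpha)=\limsup_{k\to\infty}\frac{\ln q_{k+1}}{q_k},
\]
where $p_k/q_k$ are the convergents of $\alpha$. For $\lambda>e^{\beta(\alpha)}$ and a.e.\ $\theta$ there is Anderson localization, that is, pure point spectrum with exponentially decaying eigenfunctions. For $1<\lambda<e^{\beta(\alpha)}$ the spectrum is purely singular continuous for every $\theta$. See \cite{AYZ,JL} and, for the latest results, \cite{JL2}.

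The proof of continuity uses near repetitions of the potential on both sides of the origin, so it says nothing about a sample with an edge. For $b\in\R$ let $H^b_{\alpha,\theta}$ be the operator \eqref{amo} on $\ell^2(\N)$, $\N=\{1,2,\dots\}$, with the boundary condition
\[
u(0)=b\,u(1).
\]
The plain restriction to the half-line is the Dirichlet case $b=0$. Does the Aubry--Andr\'e prediction also fail for this operator when $\lambda<e^{\beta(\alpha)}$?

Rank one theory does not decide the question. By spectral averaging \cite{SW}, $H^b_{\alpha,\theta}$ is localized for a.e.\ pair $(\theta,b)$. On the other hand, for each $\theta$ there is a dense $G_\delta$ set of $b$ with no eigenvalues in the essential spectrum \cite{G94,dRMS}. Neither statement applies to any given $b$. A fixed boundary condition or a fixed local perturbation can be treated by the method of Bourgain and Goldstein \cite{BG}, as was done for half-line CMV matrices in \cite{WD} and for exponentially decaying perturbations in \cite{DLYZ}. That method removes a null set of frequencies, which contains every $\alpha$ with $\beta(\alpha)>0$. The recent theorem of Ge and Jitomirskaya \cite{GJ} holds at a fixed frequency, but it concerns the whole line and Diophantine $\alpha$. To our knowledge, for $1<\lambda<e^{\beta(\alpha)}$ the almost sure spectral type of $H^b_{\alpha,\theta}$ has not been determined for any specified $b$.

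We determine it for all $b$.

\begin{theorem}\label{main}
Let $\alpha$ be irrational, $1<\lambda<e^{\beta(\alpha)}$ and $b\in\R$. Then $H^b_{\alpha,\theta}$ has Anderson localization for a.e.\ $\theta$.
\end{theorem}

\begin{corollary}\label{bond}
Let $1<\lambda<e^{\beta(\alpha)}$. For a.e.\ $\theta$, deleting the hopping between the sites $0$ and $1$ turns $H_{\alpha,\theta}$ into an operator with Anderson localization.
\end{corollary}

\begin{remark}\leavevmode
\begin{itemize}
\item The case $\beta(\alpha)=\infty$ is included, and then every $\lambda>1$ is covered.
\item Some phases must be excluded. Indeed, $H^0_{\alpha,0}$ is the odd part of $H_{\alpha,0}$, so its spectrum is purely singular continuous.
\item We do not describe the exceptional phases arithmetically or compute the decay rate, and we do not treat $\lambda\ge e^{\beta(\alpha)}$.
\end{itemize}
\end{remark}

Two steps of the proof can be stated separately. The first shows that continuity of the spectrum on the line helps to trap states at the edge. We use the notation $H_{\omega,\theta}$, $H^b_{\omega,\theta}$ also for rational $\omega$, and write $\mu^b_{\omega,\theta}$ for the spectral measure of $H^b_{\omega,\theta}$ and $\delta_1$.

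\begin{theorem}\label{ac}
Let $\lambda>1$, let $\alpha$ be irrational, and suppose that $H_{\alpha,\theta}$ has no eigenvalues for any $\theta$. Then for every $b$, as $\omega\to\alpha$ through the rationals,
\[
\int_\T(\mu^b_{\omega,\theta})_{\rm ac}(\R)\,d\theta\to0 .
\]
\end{theorem}

Thus a periodic approximant puts almost all its weight on edge states. At the irrational frequency such a state may still tunnel to a distant bulk state of nearly the same energy. To exclude this we compare the velocities $dE/d\theta$ of the two states. Bulk states are detected by the smallness of
\[
s_N(\theta,E)=\min\{\|(H_{\alpha,\theta}-E)u\|:\ \|u\|=1,\ \operatorname{supp}u\subset[-N,N]\}.
\]
Let $\nu$ be the density of states measure and let
\[
F(E)=\int\frac{d\nu(t)}{E-t}.
\]
The second step says that at all scales the velocity of a bulk state is given by this one function. For $\rho>0$ let $q(\rho)$ be the largest $q_k$ not exceeding $\rho^{-20}$. Call an interval $U$ of length $\rho$ \emph{admissible} if $|\sin2\pi q(\rho)\theta|\ge\rho$ on a subset of $U$ of measure at least $0.99\rho$.

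\begin{theorem}\label{bulk}
Let $\lambda>1$ and let $\rho$ be small, depending only on $\lambda$. Suppose that $\lambda^{-q(\rho)}\le\rho^{20}$, that $N\le1/\rho$, and that $U$ is an admissible interval of length $\rho$. Let $e\in C^1(U,\R)$ and $\rho^{1/4}\le|v|\le4\pi\lambda$ satisfy
\[
|e'(\theta)-v|\le\rho^{1/2},\qquad s_N(\theta,e(\theta))\le3\rho^{40}\qquad(\theta\in U).
\]
Then, with $Y=e(U)$,
\[
\big|\,|v|\,iF(E+i|Y|)-2\pi\big|\le\rho^{1/60}\qquad(E\in Y).
\]
\end{theorem}

The velocity of an edge state is, to very high accuracy, a holomorphic function of the energy. If it agreed with the bulk velocity on a substantial set, the agreement would extend into the upper half-plane, and from there to $E=\infty$, where it is impossible. This is proved in Section \ref{Strans}.

The elimination of resonances by comparing slopes of eigenvalue curves goes back to \cite{Si,FSW}, and velocities are used to separate resonant phases in \cite{GJ}. Periodic approximation of the density of states at Liouville frequencies was used in \cite{AD}. Lemma \ref{partial} is a variant of the partial localization of Jitomirskaya, Liu and Tcheremchantsev \cite{JLT}, and its proof uses the interpolation method of \cite{J}.

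\section{Preliminaries}

We fix $\lambda>1$, $\alpha$ and $b$, and omit the frequency from the notation when it equals $\alpha$. Constants $c,C>0$ depend only on $\lambda$ and $b$ unless indicated otherwise, and $R$ is a large constant of this kind. Let $I=[-2-2\lambda,2+2\lambda]$, and let $\Sigma\subset I$ be the spectrum of $H_\theta$. We write $D(x,r)$ for a complex disc and $\|x\|=\dist(x,\Z)$ for real $x$.

By $\psi$ we denote the solution of the eigenvalue equation with $\psi(1)=1$, $\psi(0)=b$. Then $\int\psi(n)^2d\mu^b_\theta=1$ for $n\ge1$. Vectors in $\ell^2(\N)$ are extended by zero to $\Z$, so that for any potential
\begin{equation}\label{chi}
Hu=H^bu+u(1)\chi,\qquad\chi=\delta_0-b\delta_1 .
\end{equation}
Outside $\Sigma$ the spectrum of $H^b_\theta$ is discrete. The corresponding eigenfunctions decay exponentially, by \eqref{chi} and the Combes--Thomas estimate.

\subsection{Lyapunov exponent}
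Let $L(E)$ be the Lyapunov exponent and $\gamma(E)=L(E)-\ln\lambda$. The function $\gamma$ is nonnegative \cite{H}, continuous, and zero on $\Sigma$ \cite{BJ}. For complex phases the exponent is an even convex piecewise linear function of $\Im\theta$ with slopes in $2\pi\Z$ \cite{A}, equal to $\ln\lambda+2\pi|\Im\theta|$ for large $|\Im\theta|$. Hence it equals $\ln\lambda+\max\{\gamma(E),2\pi|\Im\theta|\}$.

Let $A_n(\omega,\theta,E)$ be the $n$-step transfer matrix. The uniform upper bound of \cite{F}, compactness and submultiplicativity give, for every $\eps>0$,
\begin{equation}\label{upper}
\|A_n(\omega,\theta,E)\|\le C_\eps\lambda^n\exp\big(n\max\{\gamma(E),2\pi|\Im\theta|\}+\eps n\big),\qquad n\ge0 .
\end{equation}
This holds on any fixed compact set of complex $(\theta,E)$, for all $\omega$ close enough to $\alpha$. The constant may also depend on $\alpha$ and the set.

\subsection{The Borel transform of the density of states}
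For $E\notin I$ put
\[
\Phi(E)=\lambda^{-1}\exp\int\log(E-t)\,d\nu(t).
\]
Then $\Phi'/\Phi=F$, $\Phi(E)\sim E/\lambda$ at infinity, and $\ln|\Phi|=\gamma$ by the Thouless formula. For $y>0$ the functions $\gamma(x+iy)$ and $y\Re(iF(x+iy))$ are positive and nondecreasing in $y$. Harnack's inequality gives
\begin{equation}\label{grad}
y|F(x+iy)|\le\gamma(x+iy).
\end{equation}
We also have
\begin{equation}\label{cone}
|\log\Phi(x+iy)-\log\Phi(x+iy')|\le C\gamma(x+iy),\qquad0<y'<y .
\end{equation}
Indeed, with $w=y/(x-t)$,
\[
\arg(x+iy-t)-\pi1_{t>x}=\arctan w=\frac w{1+w^2}+O\Big(\frac{w^2}{1+w^2}\Big).
\]
Integration gives $|\arg\Phi(x+iy)-\pi\nu((x,\infty))|\le Cy|F(x+iy)|$, and \eqref{cone} follows from \eqref{grad} and monotonicity.

\subsection{Periodic operators}
Let $\omega=p/q$ in lowest terms. By Chambers' formula \cite{Ch},
\begin{equation}\label{chambers}
\tau(\theta,E):=\operatorname{tr}A_q(\omega,\theta,E)=\Delta(E)-2\lambda^q\cos2\pi q\theta
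\end{equation}
with a real monic polynomial $\Delta$. Let $\nu_\omega$ be the average over $\theta\in\T$ of the normalized counting measure of the zeros of $\tau(\theta,\cdot)$. Define $F_\omega$ and $\Phi_\omega$ from $\nu_\omega$ as above. Jensen's formula gives
\begin{equation}\label{jouk}
\Delta=\lambda^q(\Phi_\omega^q+\Phi_\omega^{-q}),
\end{equation}
and $\ln|\Phi_\omega|$ is the Green function of the complement of $\{\Delta\in[-2\lambda^q,2\lambda^q]\}\subset I$. In particular the analogue of \eqref{grad} holds.

\begin{lemma}\label{compare}
Let $d=\min\{1,\dist(E,I)\}>0$. Then
\[
|F(E)-F_\omega(E)|+|\log(\Phi(E)/\Phi_\omega(E))|\le C(|\alpha-\omega|+\lambda^{-2q})d^{-5}.
\]
\end{lemma}

\begin{proof}
Let $X$ be multiplication by $n$. Since $\|[H_\theta,X]\|\le2$, we have $\|X(E-H_\theta)^{-1}\delta_0\|\le2d^{-2}$. By the resolvent identity, $F(E)$ therefore differs by at most $C|\alpha-\omega|d^{-3}$ from
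\[
\int_\T\langle\delta_0,(E-H_{\omega,\theta})^{-1}\delta_0\rangle\,d\theta=\int_\T\frac{\Delta'}{q\tau}\Big(1-\frac4{\tau^2}\Big)^{-1/2}d\theta .
\]
Now $F_\omega=\int_\T\Delta'/(q\tau)\,d\theta$ and $|\Delta'/(q\tau)|\le1/d$. Comparison with the Green function of $\C\setminus I$ gives $\ln|\Phi_\omega|\ge cd$, so $|\tau|\ge c\lambda^qd^2$ by \eqref{jouk}. This proves the bound on $F-F_\omega$ if $c\lambda^qd^2\ge3$, and otherwise the bound is trivial. Finally, $F-F_\omega=O(E^{-2})$ at infinity. Apply the maximum principle to $E^2(F-F_\omega)$ on $|E|\ge R$ and integrate from infinity along a vertical line.
\end{proof}

Let $\theta,E$ be complex with $|\tau|\ge5$, so that the smaller Floquet multiplier satisfies $|\zeta|\le1/4$. Let $T(n,m)$ be the transfer matrix from $m$ to $n$, and $\mathcal M(\theta,E)=\max_{|n-m|\le q}\|T(n,m)\|$. If $\Pi_+$ is the eigenprojection of $T(m+q,m)$ for $\zeta$, then
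\[
T(n,m)\Pi_+=\frac{\zeta T(n,m)-T(n-q,m)}{\zeta-\zeta^{-1}}.
\]
For $n\ge m$, an entry of this matrix is the kernel of $G=(H_{\omega,\theta}-E)^{-1}$. The kernel is symmetric, so
\begin{equation}\label{green}
|G(n,m)|\le C\mathcal M|\tau|^{-1}4^{-|n-m|/q}.
\end{equation}

Next consider the zeros $E_j(\theta)$ of $\psi(q)-b\psi(q+1)$ at frequency $\omega$. They are the eigenvalues of a Jacobi matrix. This matrix is the restriction of $H^b_{\omega,\theta}$ to $[1,q-1]$ if $b=0$, and its restriction to $[1,q]$ with $1/b$ added at the site $q$ otherwise. At $E=E_j$ put
\[
\zeta_j=\psi(q+1),\qquad w_j=\Big(\sum_{n=1}^q\psi(n)^2\Big)^{-1}.
\]
Then $\psi(n+q)=\zeta_j\psi(n)$. For real $\theta$ the $E_j$ are real and simple, and $\sum_jw_j=1$. The singular part of $\mu^b_{\omega,\theta}$ consists of the masses $w_j(1-\zeta_j^2)$ at those $E_j$ with $|\zeta_j|<1$. So its absolutely continuous part has mass $\sum_jw_j\min\{1,\zeta_j^2\}$, and for $M>1$
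\begin{equation}\label{mass}
1-\sum_{|\zeta_j|\le1/M}\mu^b_{\omega,\theta}(\{E_j\})\le M^2(\mu^b_{\omega,\theta})_{\rm ac}(\R).
\end{equation}

\subsection{Two estimates from potential theory}
Discs $D_0,\dots,D_m$ form a \emph{chain} in a domain $\Omega$ if $4D_j\subset\Omega$ and $D_{j+1}\subset2D_j$. If $h$ is holomorphic and $|h|\le1$ in $\Omega$, the three circles theorem gives
\begin{equation}\label{chain}
\sup_{D_m}|h|\le\Big(\sup_{D_0}|h|\Big)^{2^{-m}}.
\end{equation}
The next statement is a form of Hall's lemma, cf.\ \cite[Chapter VIII]{Ga}.

\begin{lemma}\label{hall}
Let $u\ge0$ be superharmonic in the upper half of $D(0,r)$. Let $K\subset\{|x|\le r/4,\ 0<y\le r/4\}$ be a finite union of closed horizontal segments with disjoint projections to $\R$. If $u\ge t>0$ on $K$, then the total length of $K$ is at most $Cru(w_0)/t$ for every $w_0\in D(ir/2,r/10)$.
\end{lemma}

\begin{proof}
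Take $r=1$. Let $\mathcal G$ be the Green function of the half-disc, and put $V(w)=\int_K\mathcal G(w,x'+iy')\,dx'/y'$. Comparison with the half-plane gives
\[
\frac{\mathcal G(x+iy,x'+iy')}{y'}\le\frac Cy\ln\Big(1+\frac{y^2}{(x-x')^2}\Big),
\]
so $V\le C$. Hence $u\ge tV/C$ by the minimum principle. Since $\mathcal G(w_0,x'+iy')\ge cy'$ on $K$, the lemma follows.
\end{proof}

\section{Proof of Theorem \ref{ac}}

Let $\omega=p/q$. For $E$ inside a band of $H_{\omega,\theta}$ let $u$ be a Bloch solution with $|\Im(\overline{u(n)}u(n+1))|=1/(2\pi)$, and put $B_n=u(n)-bu(n+1)$. The spectral measure of $H_{\omega,\theta}$ and $\delta_n$ has density $|u(n)|^2$. The half-line $m$-function is $-u(1)/B_0$, so $(\mu^b_{\omega,\theta})_{\rm ac}$ has density $1/(2\pi^2|B_0|^2)$. The normalization implies
\begin{equation}\label{wr}
|B_n|\,|u(n+1)|\ge1/(2\pi).
\end{equation}
Double integrals below are over $\{(\theta,E):|\tau|<2\}$. By \eqref{chambers} this set has area at most $C\lambda^{-q/2}$. With $\delta=\lambda^{-q/8}$ we obtain
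\begin{equation}\label{ac1}
\int_\T(\mu^b_{\omega,\theta})_{\rm ac}(\R)\,d\theta\le C\lambda^{-q/4}+2\iint|u(1)|^21_{|B_0|<\delta}.
\end{equation}

Fix $T>1$. At frequency $\alpha$ no nonzero solution is in $\ell^2(\Z)$. By compactness there is $K$ such that
\[
T|u(1)|^2\le\sum_{|m|\le K}|u(m)|^2
\]
for all $\theta$, all $E\in I$, all solutions, and all $\omega$ close to $\alpha$. Shifting $\theta$ by multiples of $\omega$, we get
\begin{equation}\label{ac2}
\iint|u(1)|^21_{|B_0|<\delta}\le\frac1T\iint|u(0)|^2\,\#\{|m|\le K:|B_m|<\delta\}.
\end{equation}

Suppose $|B_m|,|B_{m'}|<\delta$ with $-K\le m<m'\le K$. Solving the equation from $m$ to $m'$ gives $B_{m'}=u(m+1)P(E)+O_K(\delta)$. Here $P$ is a polynomial of degree at most $2K$ whose leading coefficient is $1$ if $b=0$ and $-b$ otherwise. By \eqref{wr}, $|P(E)|\le C_K\delta^2$. Thus for each $\theta$ these energies lie in a bounded number of intervals with lengths tending to zero. The spectral measures of $H_{\omega,\theta}$ and $\delta_0$ converge weakly to a continuous measure, so the mass of these intervals tends to zero.

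At all other energies the cardinality in \eqref{ac2} is at most one. By dominated convergence, the upper limit of \eqref{ac2} is at most $1/T$. Since $T$ is arbitrary, \eqref{ac1} proves the theorem.\qed

\section{Proof of Theorem \ref{bulk}}

Let $\omega=p/q$ be the convergent with $q=q(\rho)$, so that $|\alpha-\omega|\le\rho^{20}/q$. Note that $\rho^{5/4}/2\le|Y|\le C\rho$. On the real line the imaginary part of $\log\Phi_\omega(E+i0)$ is $2\pi x(E)$, where $x(E)=\frac12\nu_\omega((E,\infty))$. By \eqref{jouk}, $|\Phi_\omega(E)|=1$ whenever $\sin2\pi qx(E)\ne0$.

Let $Y_0$ consist of those $E=e(\theta)\in Y$ for which $|\sin2\pi q\theta|\ge\rho$ and
\[
|x(E')-x(E)|\le\rho^{-2}|E'-E|\quad\text{for all }E'\in\R .
\]
By the Hardy--Littlewood inequality the last condition fails on a set of measure at most $C\rho^2$. Hence $|Y_0|\ge0.9|Y|$.

Let $E=e(\theta)\in Y_0$. The bound on $s_N$ gives a point $E^*$ in the spectrum of $H_{\omega,\theta}$ with
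\[
|E^*-E|\le3\rho^{40}+CN|\alpha-\omega|\le\rho^{18}/q .
\]
By \eqref{chambers}, $|\Delta(E^*)/(2\lambda^q)-\cos2\pi q\theta|\le\rho^{20}$. So $|\Delta(E^*)|<2\lambda^q$, and \eqref{jouk} gives $\Delta(E^*)=2\lambda^q\cos2\pi qx(E^*)$. It follows that $\|qx(E^*)\mp q\theta\|\le\rho^{18}$ for one of the signs, and therefore
\begin{equation}\label{lattice}
\|qx(E)\mp q\theta\|\le2\rho^{16}.
\end{equation}
In particular $|\Phi_\omega|=1$ on $Y_0$.

Put $h=\rho^{10}/q$. For $E$ in a set of measure at least $|Y|/2$, both $E=e(\theta)$ and $E+h=e(\theta')$ lie in $Y_0$. Then $q|x(E+h)-x(E)|\le\rho^8$ and $q|\theta'-\theta|\le\rho^9$. As $\|2q\theta\|\ge\rho/\pi$, the sign in \eqref{lattice} and the nearest integer are the same at both points. Hence
\begin{equation}\label{diffq}
x(E)-x(E+h)=|\theta'-\theta|+O(\rho^{16}/q)=\frac h{|v|}\big(1+O(\rho^{1/4})\big).
\end{equation}

The function
\[
\Psi(w)=\frac1h\int_0^hiF_\omega(w+t)\,dt=\frac ih\big(\log\Phi_\omega(w+h)-\log\Phi_\omega(w)\big)
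\]
has positive real part in the upper half-plane and is continuous up to $\R$. So $(|v|\Psi-2\pi)/(|v|\Psi+2\pi)$ is bounded by one. By \eqref{diffq} it is $O(\rho^{1/4})$ on half of $Y$. That set has harmonic measure at least $1/(4\pi)$ at each $w\in Y+i|Y|$. The two-constants theorem gives
\[
\big|\,|v|\Psi(w)-2\pi\big|\le C\rho^{1/(16\pi)}.
\]
Finally, $|\Psi(w)-iF(w)|\le Ch|Y|^{-2}+C\rho^{20}|Y|^{-5}\le\rho$ by Lemma \ref{compare}.\qed

\section{Partial decay of solutions}

At suitable scales every solution is exponentially small, relative to its local maximum, at some site of every window. No condition on the phase is needed for this.

\begin{lemma}\label{partial}
Let $k$ be large and
\begin{equation}\label{ell}
\max\{q_{k-1}/100,\ q_ke^{-\sqrt{q_{k-1}}}\}\le\ell<q_k/2 .
\end{equation}
For all $\theta\in\T$, $E\in\Sigma$ and $x\in\Z$ there is $y\in(x,x+3\ell)$ such that every solution of $H_\theta u=Eu$ satisfies
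\[
|u(y)|+|u(y+1)|\le\lambda^{-\ell/3}\max_{x\le m\le x+4\ell}|u(m)| .
\]
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{sudler}
\prod_{j=1}^m|2\sin\pi j\alpha|\ge e^{-o(\ell)},\qquad m\le2\ell .
\end{equation}
For fixed $T$, the function $\max\{\ln|2\sin\pi t|,-T\}$ is continuous with nonnegative mean. Its sum over $t=j\alpha$, $1\le j\le m$, is thus at least $-o(\ell)$. Any $q_i$ consecutive multiples of $\alpha$ are $1/(2q_i)$-separated in $\T$. Hence
\[
n(t):=\#\{1\le j\le2\ell:\|j\alpha\|\le t\}\le\min\{4tq_k,\ C\ell(t+1/q_{k-1})\}.
\]
Removing the truncation lowers the sum by at most
\[
\int_0^{e^{-T}}n(t)\frac{dt}t\le C\ell e^{-T}+\frac{C\ell}{q_{k-1}}\Big(1+\ln\frac{q_{k-1}q_k}\ell\Big)=C\ell e^{-T}+o(\ell).
\]
As $T$ is arbitrary, \eqref{sudler} follows.

Let $P(\theta)$ be the determinant of $E-H_\theta$ restricted to $[1,\ell]$. With $z=e^{2\pi i\theta}$, the function $z^\ell P$ is a polynomial of degree $2\ell$ whose leading coefficient has modulus $\lambda^\ell$. Express this coefficient by Lagrange interpolation at the phases $\theta+(x+j)\alpha$, $0\le j\le2\ell$. Each denominator is a product of two factors of the form \eqref{sudler}. So $|P(\theta+(x+j)\alpha)|\ge\lambda^\ell e^{-o(\ell)}$ for some $j$.

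By Cramer's rule and \eqref{upper}, the Green function of the interval $[x+j+1,x+j+\ell]$ between its two middle sites and its endpoints is at most $\lambda^{-\ell/2}e^{o(\ell)}$. Expressing $u$ through its values at $x+j$ and $x+j+\ell+1$ proves the lemma.
\end{proof}

Suppose in addition that $\|(H_\theta-E)\varphi\|\ge\eta\|\varphi\|$ for all $\varphi$ supported in $[n-4\ell,n+4\ell]$. Cut $u$ off at the sites $y$ given by $x=n-4\ell$ and $x=n$. This yields
\begin{equation}\label{step}
|u(n)|\le2\eta^{-1}\lambda^{-\ell/3}\max_{|m-n|\le4\ell}|u(m)| .
\end{equation}

\section{Edge curves}

From now on $1<\lambda<e^{\beta(\alpha)}$. We use the following parameters.
\begin{itemize}
\item $0<\sigma<\frac12\ln\lambda$ is such that $\ln\lambda+2\sigma<\beta(\alpha)$.
\item $\eps>0$ is so small that all the quantities $C\eps$ below are less than $\sigma/100$.
\item $M\ge100$ is a constant depending only on $\lambda,b$, chosen in Section \ref{Strans}.
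\item $k_0$ is a large index with $Q\ge\lambda^qe^{2\sigma q}$, where $q=q_{k_0}$ and $Q=q_{k_0+1}$. Limits are taken along such indices, and $\omega=p_{k_0}/q$.
\item $S=2\lfloor Q\lambda^{-q}e^{-\sigma q}\rfloor$. Then $e^{\sigma q}\le S\le Q/q$ and $\ln Q\le C_\sigma\ln S$.
\end{itemize}

Let $\tilde H_\theta$ have the potential of $H_{\alpha,\theta}$ on $[1,qS]$ and that of $H_{\omega,\theta}$ elsewhere. The difference $W=\tilde H_\theta-H_{\omega,\theta}$ satisfies
\begin{equation}\label{W}
\|W\|\le Ce^{2\pi|\Im\theta|}\lambda^{-q}e^{-\sigma q}.
\end{equation}
Call a point $(\theta,E)$ of a fixed large compact set \emph{regular} if $|\tau|\ge5$ and $\mathcal M/|\tau|\le\lambda^qe^{\sigma q/4}$. At such a point \eqref{green} gives $\|G\|\le\lambda^qe^{\sigma q/3}$, and the same bound holds after conjugation by the weights $2^{\pm n/q}$. By the Neumann series, $\tilde G=(\tilde H_\theta-E)^{-1}$ exists and
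\begin{equation}\label{Gt}
\|\tilde G\|\le e^{Cq},\qquad|\tilde G(n,m)|\le e^{Cq}2^{-|n-m|/q}.
\end{equation}
Put
\[
g(\theta,E)=(\tilde G\chi)(0).
\]
If moreover $E$ is an eigenvalue of $\tilde H^b_\theta$, then by \eqref{chi} the eigenvector with first entry $1$ is $\tilde G\chi$. In that case $g(\theta,E)=0$.

\begin{theorem}\label{edge}
There are $r_1\in[q^{-C},q^{-9}]$ and a family of at most $q^C$ pairs $(J,\cE)$ with the following properties. Each $J$ is an interval of length $r_1/10$ with some center $\theta_1$, and $\cE$ is holomorphic in $D(\theta_1,r_1)$ and real for real $\theta$. On this disc:
\begin{enumerate}
\item[(a)] $\cE(\theta)$ is an eigenvalue of $\tilde H^b_\theta$, the point $(\theta,\cE(\theta))$ is regular, $|\tau(\theta,\cE(\theta))|\ge M/8$, and $\gamma(\cE(\theta))\le2\eps$;
\item[(b)] $e^{-q^C}\le|\cE'|\le C$ and $|\cE''/\cE'|\le1/(100r_1)$.
\end{enumerate}
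Let $\mathcal W_\theta$ be the union of the intervals $\{|E-\cE(\theta)|\le2^{-S/4}\}$ over the pairs with $\theta\in J$. Then
\begin{equation}\label{capture}
\int_\T\mu^b_\theta(\Sigma\setminus\mathcal W_\theta)\,d\theta\to0 .
\end{equation}
\end{theorem}

\begin{proof}
{\bf Step 1: periodic edge states.} The discriminant $\prod_{i<j}(E_i-E_j)^2$ is a nonzero trigonometric polynomial of degree at most $q^2$. Put $r_0=q^{-9}$ and divide $\T$ into intervals of length $r_0/4$. Discard those whose center is within $2q^{-5}$ of a complex zero of the discriminant. Their total length is $O(q^{-3})$.

Let $\theta_0$ be the center of a remaining interval. On $D(\theta_0,q^{-5})$ each $E_j$ is holomorphic and bounded. At $E=E_j$, the functions $\zeta_j^{\pm1}$, $1/w_j$ and $\psi(1),\dots,\psi(q)$ are bounded by $e^{Cq}$. Also $1/w_j$ has no zeros, since $E_j$ is a simple eigenvalue of a complex symmetric matrix, and $1/w_j(\theta_0)\ge1$. By Harnack's inequality, $|\zeta_j|$ and $|w_j|$ stay within a factor $2$ of their central values on $D(\theta_0,q^{-7})$. Apply the two-constants theorem to $\ln\sum_{n=1}^q|\psi(n)|^2$ in each half of this disc. We obtain
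\begin{equation}\label{norm}
\sum_{n=1}^q|\psi(n)|^2\le C\Big|\sum_{n=1}^q\psi(n)^2\Big|\quad\text{on }D(\theta_0,r_0).
\end{equation}
Call $j$ \emph{relevant} if $|\zeta_j(\theta_0)|\le2/M$ and $\gamma(E_j(\theta_0))\le\eps$. For relevant $j$ we have $|\tau(\theta,E_j)|\ge M/5$ and $\gamma(E_j)\le3\eps/2$ on $D(\theta_0,r_0)$. So $(\theta,E_j)$ is regular by \eqref{upper}.

{\bf Step 2: perturbation.} Let $j$ be relevant and $\theta\in D(\theta_0,r_0)$. Write $u\cdot u'=\sum u(n)u'(n)$, regard $\psi$ as a vector in $\ell^2(\N)$, and put $\Pi u=(\psi\cdot u)\psi/(\psi\cdot\psi)$. By \eqref{norm}, $\|\Pi\|\le C$.

If $u\in\ell^2(\N)$ and $\Pi u=0$, then $\chi\cdot Gu=G\chi\cdot u=\psi\cdot u=0$. Thus $Gu$ obeys the boundary condition. It follows that $E_j$ is an isolated simple eigenvalue of $H^b_{\omega,\theta}$ with reduced resolvent $(1-\Pi)1_\N G(1-\Pi)$, of norm at most $C\lambda^qe^{\sigma q/3}$.

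By \eqref{W} and analytic perturbation theory, $\tilde H^b_\theta$ has a simple eigenvalue $\cE(\theta)$ with $|\cE-E_j|\le C\|W\|$. It is holomorphic in $\theta$, and its eigenprojection is within $e^{-\sigma q/2}$ of $\Pi$. Near $E_j$ we have $|\partial_E\tau|\le\lambda^qe^{C\eps q}$, by \eqref{upper} and Cauchy's estimate. Hence (a) holds on $D(\theta_0,r_0)$.

{\bf Step 3: the curve is not flat.} We claim that
\begin{equation}\label{nonflat}
\sup_{D(\theta_0,r_0/4)}|\cE'|\ge e^{-q^C}.
\end{equation}
Suppose the supremum is at most $e^{-T}$ with $T\ge q^2$, and let $E_0=\cE(\theta_0)$. Since $g$ vanishes on the curve, \eqref{Gt} gives $|g(\theta,E_0)|\le e^{Cq-T}$ on $D(\theta_0,r_0/4)$. For some $\theta_*\in\C$,
\[
\tau(\theta,E_0)=4\lambda^q\sin\pi q(\theta+\theta_*)\sin\pi q(\theta-\theta_*).
\]
Let $\Omega$ be the strip $r_0/100<\Im\theta<R$ with the $r_0/100$-neighborhood of $\pm\theta_*+\Z/q$ removed. There $|\tau(\theta,E_0)|\ge cr_0^2\lambda^qe^{2\pi q\Im\theta}$. So $(\theta,E_0)$ is regular by \eqref{upper}, and $|g|\le e^{Cq}$ on $\Omega$.

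On the line $\Im\theta=R-1$ the diagonal of $\tilde H_\theta-E_0$ dominates, so $|g|\ge c$. The zeros $\pm\theta_*+\Z/q$ form two rows of spacing $1/q$. Therefore a chain of $O(\ln q)$ discs in $\Omega$ joins a disc inside $D(\theta_0,r_0/4)$ to this line, passing midway between two zeros if necessary. By \eqref{chain}, $c\le\exp(Cq-q^{-C}T)$. This proves \eqref{nonflat}.

By Jensen's formula, $\cE'$ has at most $q^C$ zeros in $D(\theta_0,r_0/2)$. Choose $C_1$ so that their $3q^{-C_1}$-neighborhoods cover at most a fraction $q^{-3}$ of our interval. Divide out the zeros and apply Harnack's inequality. At points of $D(\theta_0,r_0/4)$ at distance at least $q^{-C_1}$ from the zeros, this gives $|\cE'|\ge e^{-q^C}$ and $|\cE''/\cE'|\le q^C$.

Let $r_1$ be a sufficiently high power of $1/q$, adjusted so that our interval divides into intervals $J$ of length $r_1/10$. Keep the pairs $(J,\cE)$ whose center is at distance at least $2q^{-C_1}$ from the zeros. They satisfy (b), the upper bound following from $|\cE'|\le4\pi\lambda$ on the real line. Counting all $j$, the phases discarded so far have measure $O(q^{-2})$.

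{\bf Step 4: proof of \eqref{capture}.} Let $\theta$ be a real phase that was not discarded, and let $\mathcal P$ be the spectral projection of $H^b_\theta$ for $\Sigma\setminus\mathcal W_\theta$. Let $\varphi_j$ be the normalized eigenvectors of $H^b_{\omega,\theta}$ with $|\zeta_j(\theta)|\le1/M$. We claim that $\|\mathcal P\varphi_j\|\le Ce^{-\sigma q/2}$.

If $j$ is relevant, $\varphi_j$ is within $Ce^{-\sigma q/2}$ of a normalized eigenvector $\tilde\varphi$ of $\tilde H^b_\theta$. By \eqref{Gt}, $\|(H^b_\theta-\cE(\theta))\tilde\varphi\|\le2^{-S/2}$, so $\|\mathcal P\tilde\varphi\|\le2^{-S/4}$. If $j$ is not relevant, then $\gamma(E_j(\theta))\ge\eps/2$, so $\dist(E_j,\Sigma)$ is bounded below independently of $q$. In this case the claim follows from
\[
\|(H^b_\theta-E_j)\varphi_j\|\le Cq|\alpha-\omega|\le C/Q .
\]

Expanding $\delta_1$ and using \eqref{mass}, we get
\[
\|\mathcal P\delta_1\|\le M(\mu^b_{\omega,\theta})_{\rm ac}(\R)^{1/2}+Cqe^{-\sigma q/2}.
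\]
By \cite{AYZ}, $H_\theta$ has no eigenvalues for any $\theta$ when $1<\lambda<e^{\beta(\alpha)}$, including when $\beta(\alpha)=\infty$. So Theorem \ref{ac} gives \eqref{capture}.
\end{proof}

\section{Transversality}\label{Strans}

Fix a pair $(J,\cE)$ and put
\[
v=\cE'(\theta_1),\qquad E_1=\cE(\theta_1),\qquad r=|v|r_1/2 .
\]
By (b), $|\cE'/v-1|\le1/50$, so $\cE$ has a holomorphic inverse $\vartheta$ on $D(E_1,r)$. Define
\[
a(E)=2\pi\sgn(v)\,\vartheta'(E),\qquad f(E)=\frac{iF(E)-a(E)}{iF(E)+a(E)}.
\]
Since $\Re(iF)>0$ and $|\arg a|\le1/10$, we have $|f|\le C$ in the upper half of $D(E_1,r)$. By Theorem \ref{bulk}, $f$ is small above any energy at which $\cE$ is nearly tangent to a curve of bulk states. The following estimate limits how often this can happen.

\begin{theorem}\label{trans}
Let $E_*=E_1+ir/2$ and $D_0=D(E_*,r/100)$. Then
\[
\sup_{D_0}|f|>\exp(-S^{1/8}).
\]
\end{theorem}

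\begin{proof}
Suppose that $|f|\le\exp(-S^{1/8})$ on $D_0$.

{\bf Step 1: $r\ge e^{-C\eps q}$.} Let $E=E_1+iy$ with $y>0$ small. Differentiating \eqref{jouk} and using \eqref{grad} for $F_\omega$, we find
\[
|\Delta'|=q\lambda^q|\Phi_\omega^q-\Phi_\omega^{-q}|\,|F_\omega|\ge\lambda^qy|F_\omega|^2 .
\]
On the other hand $|\Delta'|\le\lambda^qe^{C\eps q}$ by \eqref{upper}. Take $y=e^{-C_2\eps q}$ with $C_2$ large. Then Lemma \ref{compare} gives $y|F(E_1+iy)|\le e^{-\eps q}$. But $y\Re(iF(E_1+iy))$ is nondecreasing in $y$. By our assumption its value at $y=r/2$ is at least $\pi r/(2|v|)\ge q^{-C}$. Hence $r/2\ge e^{-C_2\eps q}$.

{\bf Step 2: continuation of the curve.} We use $z=e^{-2\pi i\sgn(v)\theta}$ in place of $\theta$. The edge curve becomes a function $z(E)$ with $z'/z=-ia$ and $0<\ln|z(E_*)|\le2\pi r_1$. Define, for all $E\notin I$,
\[
Z(E)=\xi\Phi(E),\qquad\xi=z(E_*)/\Phi(E_*).
\]
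Then $|\ln|\xi||\le3\eps$. Since $Z'/Z=F$, our assumption gives $|Z/z-1|\le\exp(-S^{1/8})$ on $D_0$. As $g$ vanishes on the edge curve, \eqref{Gt} gives
\begin{equation}\label{small}
|g(Z(E),E)|\le\exp(Cq-S^{1/8}),\qquad E\in D_0 .
\end{equation}
We will show that $g(Z(E),E)$ extends holomorphically to
\[
\Omega=\{R<|E|\le\infty\}\cup\bigcup_{y\ge r/2}D(E_1+iy,y/10).
\]

Put $T(E)=\tau(Z(E),E)\Phi(E)^{-q}$. By \eqref{chambers}, \eqref{jouk}, Lemma \ref{compare} and Step 1,
\begin{equation}\label{T}
T=\lambda^q(1-\xi^q)\big(1-(Z\Phi)^{-q}\big)+O(e^{-\sigma q})\quad\text{on }\Omega .
\end{equation}
We have $|T(E_*)|\ge M/24$. Indeed, if $|\Phi(E_*)|^q\le3$ this follows from (a). Otherwise $|\xi|^q\le1/2$, and \eqref{T} gives $|T(E_*)|\ge\lambda^q/4$. In particular $\xi^q\ne1$.

Next we claim that
\begin{equation}\label{mono}
|1-(Z\Phi)^{-q}(E)|\ge c\,|1-(Z\Phi)^{-q}(E_*)|,\qquad E\in\Omega .
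\end{equation}
This is clear for $|E|>R$. Let $E\in D(E_1+iy,y/10)$, $\Xi=q\log(Z\Phi)$ and $t=q\gamma(E_1+iy)$. We have $q\gamma(E_*)\le t$, and $q\gamma(E)\ge9t/11$ by Harnack's inequality. Together with \eqref{grad} and \eqref{cone}, this gives
\[
\Re\,\Xi(E)\ge2q\gamma(E)-q\gamma(E_*)\ge t/2,\qquad|\Xi(E)-\Xi(E_*)|\le Ct .
\]
Also $\Re\,\Xi(E_*)>0$. So the left side of \eqref{mono} is at least $c\min\{1,t\}$, while $|e^{-\Xi(E)}-e^{-\Xi(E_*)}|\le C\min\{1,t\}$. This proves \eqref{mono}.

Consequently $|T|\ge cM$ on $\Omega$, with $c$ independent of $M$. We choose $M$ so that $cM\ge5$. Then $|\tau(Z(E),E)|\ge5|\Phi(E)|^q$. For $|E|\le2R$, \eqref{upper} gives $\mathcal M\le\lambda^q|\Phi|^qe^{C\eps q}$. So $(Z(E),E)$ is regular for all $E\in\Omega$ with $|E|\le2R$.

{\bf Step 3: the point at infinity.} Along $z=Z(E)$, the operator $E^{-1}(H_{\omega,\theta}-E)$ is holomorphic on $R<|E|\le\infty$. It is invertible at finite $E$ because $|\tau|\ge5$. At infinity it is diagonal with entries $\xi e^{-2\pi i\sgn(v)n\omega}-1$, so it is invertible because $\xi^q\ne1$. The maximum principle gives $\|EG\|\le2R\lambda^qe^{\sigma q/3}$ for $|E|\ge2R$. There $\|W/E\|\le C\lambda^{-q}e^{-\sigma q}$ by \eqref{W}, so the Neumann series for $\tilde G$ converges.

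Thus $h(E)=Eg(Z(E),E)$ is holomorphic in $\Omega$, and
\[
|h|\le e^{Cq},\qquad|h(\infty)|=|\xi-1|^{-1}\ge1/3 .
\]
Join $D_0$ to infinity by a chain in $\Omega$, using the coordinate $1/E$ for $|E|>R$. By Step 1, $C\ln(1/r)\le C\eps q$ discs suffice. Now \eqref{chain} and \eqref{small} give
\[
1/3\le\exp\big(Cq-e^{-C\eps q}S^{1/8}\big).
\]
This contradicts $S\ge e^{\sigma q}$.
\end{proof}

\section{Proofs of Theorem \ref{main} and Corollary \ref{bond}}

We keep the pair $(J,\cE)$ and the notation of Section \ref{Strans}. Now $\psi$ denotes the solution at frequency $\alpha$, and $\tilde\psi_\theta=\tilde G\chi$ is the eigenvector of $\tilde H^b_\theta$ for $\cE(\theta)$. Put $\kappa=\exp(-S^{1/4})$, so that $|v|\ge\kappa$. For $k>k_0$ let
\[
N_k=50q_k,\qquad\rho_k=\lceil q_k/\kappa\rceil^{-120},\qquad\eta_k=\rho_k^{40}.
\]
Let $m_{k_0+1}=qS/2$, and $m_k=\max\{10q_{k-1},\lceil q_k\eta_{k-1}\rceil\}$ for $k\ge k_0+2$. Then $m_k\le10q_k$ and $\ln(1/\eta_k)\le Cq_k^{1/4}$. Moreover,
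\begin{equation}\label{scales}
\ln(1/\eta_{k_0+1})\le CS^{1/4},\qquad\ln(1/\eta_k)\le Cm_k^{1/4}\quad(k\ge k_0+2).
\end{equation}
For the last bound, note that $m_k\ge S$, and that either $m_k\ge\sqrt{q_k}$ or $\ln q_k\le2\ln(1/\eta_{k-1})\le Cq_{k-1}^{1/4}$.

Let $\cA$ be the set of $(\theta,E)\in J\times\Sigma$ such that
\[
|E-\cE(\theta)|\le2^{-S/4},\qquad|\psi(n)|\le qn\quad\text{for all }n\ge1 .
\]
Let $\cA_k$ be the set of points of $\cA$ with $s_{N_j}(\theta,E)>\eta_j$ for all $k_0<j<k$. These sets decrease, and $\cA_{k_0+1}=\cA$.

\begin{lemma}\label{decay}
Let $(\theta,E)\in\cA_k$ and $\psi_k=1_{[1,m_k]}\psi$. Then
\begin{equation}\label{quasi}
\|\psi_k-\tilde\psi_\theta\|\le2^{-S/7},\qquad\|(H^b_\theta-E)\psi_k\|\le\eta_k,
\end{equation}
and $|\psi(n)|\le e^{-cn}$ for $Q\le n\le m_k+1$.
\end{lemma}

\begin{proof}
The point $(\theta,E)$ is regular, and
\[
(\tilde H_\theta-E)1_{[1,qS]}\psi=\chi+\psi(qS)\delta_{qS+1}-\psi(qS+1)\delta_{qS}.
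\]
Apply $\tilde G$ and use \eqref{Gt} and the resolvent identity. With $m=qS/2$ we get
\[
\|1_{[1,m]}\psi-\tilde\psi_\theta\|+|\psi(m)|+|\psi(m+1)|\le2^{-S/5}.
\]
This settles $k=k_0+1$.

Let $k\ge k_0+2$. Take $y$ from Lemma \ref{partial} with $x=Q$ and $\ell=\lfloor Q/3\rfloor$. The inequality $s_{N_{k_0+1}}>\eta_{k_0+1}$ and \eqref{scales} give $\|1_{(m,y]}\psi\|\le2^{-S/6}$. It remains to show that, for $k_0<j<k$,
\begin{equation}\label{range}
|\psi(n)|\le e^{-cn},\qquad\max\{Q,m_j\}\le n\le m_{j+1}+1,
\end{equation}
since \eqref{quasi} then follows from \eqref{scales}.

{\bf Case 1: $n\le40q_j$.} The length $\ell=\lfloor n/100\rfloor$ satisfies \eqref{ell} at the index $j$. So \eqref{step} with $\eta=\eta_j$ and \eqref{scales} give \eqref{range}.

{\bf Case 2: $n>40q_j$.} Then $n\le2q_{j+1}\eta_j$. Put $\ell=\lfloor q_j/3\rfloor$ and let $n'\in[n/2,3n/2]$. A shift by a multiple of $q_j$ moves $[n'-4\ell,n'+4\ell]$ into $[-N_j,N_j]$. It changes the potential by at most $Cn/(q_jq_{j+1})\le\eta_j/2$. Thus \eqref{step} gives
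\[
|\psi(n')|\le\lambda^{-\ell/4}\max_{|i-n'|\le4\ell}|\psi(i)| .
\]
Iterating $\lfloor n/(8\ell)\rfloor$ times from $n'=n$ proves \eqref{range}.
\end{proof}

\begin{lemma}\label{two}
If $(\theta,E)$ and $(\theta',E')$ belong to $\cA_k$, then
\[
|(E-\cE(\theta))-(E'-\cE(\theta'))|\le\kappa^4|\theta-\theta'|+C\eta_k .
\]
\end{lemma}

\begin{proof}
For $|\theta-\theta'|\ge2^{-S/8}$ this follows from the definition of $\cA$. Otherwise, by \eqref{quasi} and \eqref{Gt}, the corresponding vectors $\psi_k$ and $\psi_k'$ are both within $2^{-S/9}$ of $\tilde\psi_\theta$, whose norm is at least one. Self-adjointness gives
\[
(E-E')\langle\psi_k,\psi_k'\rangle=\langle(H^b_\theta-H^b_{\theta'})\psi_k,\psi_k'\rangle+O(\eta_k\|\tilde\psi_\theta\|).
\]
We also have $\cE'(\theta)\|\tilde\psi_\theta\|^2=\langle(\partial_\theta\tilde H_\theta)\tilde\psi_\theta,\tilde\psi_\theta\rangle$, and the part of $\tilde\psi_\theta$ outside $[1,qS]$ has norm at most $2^{-S/2}$. Hence
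\[
E-E'=(\theta-\theta')\big(\cE'(\theta)+O(2^{-S/9})\big)+O(\eta_k).
\]
Since $|\cE''|\le q^C$, the lemma follows.
\end{proof}

\begin{lemma}\label{elim}
The set of $\theta$ for which there is $E$ with $(\theta,E)\in\cA\setminus\bigcap_k\cA_k$ has outer measure at most $CS^{-1/8}$.
\end{lemma}

\begin{proof}
Fix $k$ and drop the index from $N_k,\rho_k,\eta_k$. Let $e_i(\theta)$ be the eigenvalues of the restriction of $H^b_\theta$ to $[1,m_k]$. They are simple and real analytic, with $|e_i'|\le4\pi\lambda$. If $(\theta,E)\in\cA_k\setminus\cA_{k+1}$, then by \eqref{quasi} there is $i$ with
\begin{equation}\label{wit}
|E-e_i(\theta)|\le\eta,\qquad s_N(\theta,e_i(\theta))\le2\eta .
\end{equation}
Let $B_i$ be the set of phases that arise in this way.

Let $P(\theta,E)$ be the characteristic polynomial of the restriction. For $t\ne0$ the resultant
\[
\prod_i(\partial_\theta P+t\,\partial_EP)(\theta,e_i(\theta))
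\]
is a trigonometric polynomial of degree at most $N^2$. It vanishes exactly where some $e_i'$ equals $t$. It is not identically zero, since the $e_i$ are analytic and periodic. So $e_i'$ takes each nonzero value at most $2N^2$ times, and its total variation is at most $CN^2$.

Similarly, if $s_N(\theta,e_i(\theta))=\eta'$ for some $i$, then $\theta$ is a zero of
\[
\prod_i\det\big(1_{[-N,N]}(H_\theta-e_i(\theta))^21_{[-N,N]}-\eta'^2\big),
\]
with determinants taken on $\ell^2([-N,N])$. This trigonometric polynomial has degree at most $CN^2$. Fix $\eta'\in(2\eta,3\eta)$ for which it is not identically zero.

Divide $\T$ into closed intervals $U$ of length $\rho$. Discard those that contain a zero of the last polynomial, those on which some $e_i'$ oscillates by more than $\rho^{1/2}$, and those that are not admissible. Their total length is at most $CN^3\rho^{1/2}$. For each remaining $U$ and each $i$ with $B_i\cap U\ne\emptyset$, choose $(\theta_U,E_U)\in\cA_k$ satisfying \eqref{wit}, with $\theta_U\in U$. By continuity, $s_N(\theta,e_i(\theta))<3\eta$ on all of $U$. Put $v_U=e_i'(\theta_U)$.

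{\bf Case 1: $|v_U-\cE'(\theta_U)|\ge\kappa^2|v|$.} Then $|e_i'-\cE'|\ge\kappa^3/2$ on $U$. By Lemma \ref{two} and \eqref{wit}, $B_i\cap U$ has diameter at most $C\eta\kappa^{-3}$. There are at most $N/\rho$ pairs $(i,U)$. Summed over all $k$, these sets and the discarded intervals have measure at most $\sum_kCN_k^3\rho_k^{1/2}\le\kappa$.

{\bf Case 2: $|v_U-\cE'(\theta_U)|<\kappa^2|v|$.} Let $Y_U=e_i(U)$. This interval lies within $r/4$ of $E_1$, and its length is between $0.9|v|\rho$ and $1.1|v|\rho$. On $Y_U+i|Y_U|$, Theorem \ref{bulk} gives $|v_U|\,iF=2\pi+O(\kappa^2)$, while (b) gives $|v_U|\,a=2\pi+O(\kappa^2)$. Therefore
\begin{equation}\label{fsmall}
|f|\le\kappa\quad\text{on }Y_U+i|Y_U| .
\end{equation}

We estimate the intervals of Case 2 for all $k$ together. From any finite collection of them select a subcollection such that the concentric intervals $20U$ are disjoint and the intervals $60U$ cover the collection. Let $U\ne U'$ be selected, of levels $k\le k'$. Both chosen points lie in $\cA_k$, and $|\theta_U-\theta_{U'}|\ge9\rho_k$. Lemma \ref{two} gives $|E_U-E_{U'}|\ge8|v|\rho_k$. So $Y_U$ and $Y_{U'}$ are disjoint.

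Apply Lemma \ref{hall} to $\ln(C/|f|)$, using \eqref{fsmall} and Theorem \ref{trans}. It gives $\sum|Y_U|\le CrS^{1/8}/S^{1/4}$ for the selected intervals. Hence the union of all the intervals of Case 2 has measure at most $Cr_1S^{-1/8}$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main}]
Let $\mathcal B_\theta$ be the set of $E\in\Sigma$ for which $\psi$ does not decay exponentially at $+\infty$. It does not depend on $k_0$. By Lemma \ref{decay}, $\psi$ decays exponentially at every point of $\bigcap_k\cA_k$. Apply Lemma \ref{elim} to each pair $(J,\cE)$. Outside a set of phases of measure at most $q^CS^{-1/8}=o(1)$, every $E\in\mathcal B_\theta\cap\mathcal W_\theta$ then has $|\psi(n)|>qn$ for some $n\ge1$. For these phases Chebyshev's inequality gives
\[
\mu^b_\theta(\mathcal B_\theta)\le\mu^b_\theta(\Sigma\setminus\mathcal W_\theta)+\sum_{n\ge1}(qn)^{-2}.
\]
Letting $k_0\to\infty$ and using \eqref{capture}, we obtain $\mu^b_\theta(\mathcal B_\theta)=0$ for a.e.\ $\theta$.

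For such $\theta$ the measure $\mu^b_\theta$ is carried by eigenvalues with exponentially decaying eigenfunctions. The vector $\delta_1$ is cyclic, so these eigenfunctions form a basis.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{bond}]
By the reflection $n\mapsto1-n$ of the left half-line, the operator with the bond deleted is unitarily equivalent to $H^0_{\alpha,\theta}\oplus H^0_{\alpha,-\theta-\alpha}$. Apply Theorem \ref{main} to both summands.
\end{proof}

\end{document}
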